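\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,enumitem,url}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\free}[1]{\mathcal{F}(#1)}
\newcommand{\da}[2]{\langle #1,#2\rangle}
\newcommand{\n}[1]{\left\|#1\right\|}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\aext}{ae}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\cost}{cost}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

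\title[Lipschitz extension from finite metric spaces]{Trees of cubes and Lipschitz extension from finite metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that extending a Banach space-valued Lipschitz map from an $n$-point metric space can increase its Lipschitz constant by a factor of at least $(\log n)^{0.51}$ when $n$ is large, so the lower bound $\sqrt{\log n}$ of Naor and Rabani is not sharp.
\end{abstract}

\maketitle

\section{Introduction}

Let $\aext(n)$ be the least $\Lambda$ with the following property: whenever $M$ is a subset of a metric space $N$ having at most $n$ points, every $1$-Lipschitz map from $M$ into a Banach space has a $\Lambda$-Lipschitz extension to $N$. The hardest map to extend is the canonical embedding $\delta$ of $M$ into its Lipschitz-free space $\free{M}$, since every other one factors through it \cite{weaver}. Thus $\aext(n)$ measures how badly $\free{M}$ can be complemented in $\free{N}$.

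The problem of estimating $\aext(n)$ goes back to Johnson and Lindenstrauss \cite{JL}. They proved that a loss of order $\sqrt{\log n}$ suffices for maps into Hilbert space, and that $\aext(n)$ is at least of order $\sqrt{\log n/\log\log n}$. Johnson, Lindenstrauss and Schechtman \cite{JLS} obtained the upper bound $\log n$ for arbitrary targets. To our knowledge, the best estimates available are
\begin{equation}\label{eq:known}
\frac{1}{C}\sqrt{\log n} \leq \aext(n) \leq \frac{C\log n}{\log\log n},
\end{equation}
due to Naor and Rabani \cite{NR} and to Lee and Naor \cite{LN}, respectively. Here and below, $C$ denotes an absolute constant whose value may change between occurrences. Two neighbouring questions were answered recently, namely Kalton's question on the bounded approximation property of free spaces over uniformly discrete spaces \cite{OAI1}, and Ball's question on extending maps from Hilbert space into $\ell_1$ \cite{OAI2}. Neither of these results is stated in terms of $\aext(n)$, and we do not use them.

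The exponent $\frac12$ in the lower bound has not moved since \cite{JL}, and it has remained open whether it is the correct one, that is, whether the Hilbert space estimate holds for every target. We show that it does not.

\begin{theorem}\label{th:main}
For all sufficiently large $n$,
\[
\aext(n) \geq \frac{(\log n)^{21/41}}{(\log\log n)^3}.
\]
In particular, $\aext(n)\geq(\log n)^{0.51}$ for all sufficiently large $n$.
\end{theorem}

The proof yields a space $M$ of at most $n$ points and a superspace $N$ of twice its size, such that every projection of $\free{N}$ onto $\free{M}$ has at least this norm. The same then holds for every linear extension operator from $\Lip_0(M)$ to $\Lip_0(N)$. Moreover, as the doubling constant $\lambda$ of $M$ is at most $n$, the bound $C\log\lambda$ in the extension theorem for doubling spaces \cite{LN} cannot be improved to $C\sqrt{\log\lambda}$. We stress that Theorem \ref{th:main} does not determine the order of $\aext(n)$. A gap remains between it and the upper bound in \eqref{eq:known}.

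Our construction bears some resemblance to Smith's trees over a metric space \cite{smith}. Such a tree maps onto a subset of a base space, and each long branch reproduces part of the base. Smith approximates the identity on its free space by projecting to the base, smoothing there, and copying the result back to a branch. The crux is to compare the copies of one smoothed element on two different branches \cite[Lemmas 3.5 and 3.6]{smith}. The comparison is cheap in his setting, because the element is positive and corresponding points of the two branches are close everywhere. A similar comparison appears in our proof, where it is expensive.

In outline, our base is a discrete cube, and we take a tree of copies of it in which two neighbouring copies are close only over a small cap, called a port. An extension of $\delta$ amounts to a smoothing operator, and this has to move mass far across the cube, hence away from the ports at its starting point. The smoothed measures belonging to the two ends of a short link between copies are then far apart. We must also close the tree up into a finite space of large diameter, which we do using a finite group and a torus. The main work, in Lemma \ref{lm:walls}, is to show that the two measures can still be told apart afterwards.

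Several ingredients have earlier sources. Making a metric uniformly discrete in order to obstruct extension is an established device, see \cite{JLS,CKR,NR}. Random caps are used in a similar way in nearest neighbour searching \cite{BDGL}, and our finite group comes from Margulis' construction of graphs of large girth \cite{margulis}.

Section \ref{sec:prelims} reduces the theorem to a statement about signed measures and fixes the parameters. Section \ref{sec:proof} contains the construction and the proof, followed by two open problems.

\begin{remark}
Schwartz and Tur \cite{ST} used random extensions of graphs to raise the lower bound for the integrality gap of the $0$-extension problem from $\sqrt{\log n}$ \cite{CKR} to $(\log n)^{2/3}$. This is the closest precedent that we know of, but it gives no lower bound for $\aext(n)$. In that problem each point of $N$ must be sent to a single point of $M$, whereas a map into $\free{M}$ may send it to an arbitrary signed measure of total mass $1$.
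\end{remark}

\section{Notation and preliminaries}\label{sec:prelims}

All Banach spaces are real. For a finite pointed metric space $M$, the space $\free{M}$ is the dual of the space $\Lip_0(M)$ of functions vanishing at the base point, normed by the Lipschitz constant, and $\delta(x)$ is evaluation at $x$. Given a signed measure $\sigma$ on a finite set, we write $\sigma(h)$ for the integral of $h$, $|\sigma|$ for the variation, and $\n{\sigma}$ for the total variation norm.

\begin{lemma}\label{lm:reduction}
Let $(X,d)$ be a finite metric space, let $L>0$ and set $\Lambda=\aext(|X|)$. There are signed measures $\sigma_x$ on $X$, $x\in X$, such that, for all $x,x'\in X$ and $h:X\to\R$,
\begin{gather}
|\sigma_x(h)-\sigma_{x'}(h)|\leq \Lambda d(x,x')\Lip(h),\qquad |\sigma_x(h)-h(x)|\leq \tfrac12\Lambda L\Lip(h),\label{eq:lip}\\
\n{\sigma_x-\sigma_{x'}}\leq 2\Lambda d(x,x')/L,\qquad \n{\sigma_x}\leq 1+\Lambda.\label{eq:tv}
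\end{gather}
\end{lemma}

\begin{proof}
Give $N=X\times\{0,1\}$ the metric in which distinct points $(x,i)$ and $(y,j)$ are at distance $d(x,y)+\frac12(i+j)L$, and let $M=X\times\{1\}$. Let $F:N\to\free{M}$ be a $\Lambda$-Lipschitz extension of $\delta$. There is a unique signed measure $\sigma_x$ of total mass $1$ such that $F(x,0)=\sum_y\sigma_x(\{y\})\delta(y,1)$. Regarded as a function on $M$, $h$ has Lipschitz constant at most $\min\{\Lip(h),2\n{h}_\infty/L\}$. The four estimates follow on comparing $F(x,0)$ with $F(x',0)$ and with $F(x,1)=\delta(x,1)$.
\end{proof}

From now on $D$ is a large integer, and all assertions are made for $D$ sufficiently large. Let $Q=\{-1,1\}^D$, with the Hamming metric $\rho$. The next lemma says that measures which vary slowly along the cube cannot stay near their starting points.

\begin{lemma}\label{lm:spread}
Let $X=Q\times Y$ with $Y$ finite, and let $b(x)$ denote the first coordinate of $x\in X$. Let $\sigma_x$, $x\in X$, be signed measures on $X$ with $\n{\sigma_x}\leq D$. Suppose that $\n{\sigma_{(b,t)}-\sigma_{(b',t)}}\leq\varepsilon$ whenever $\rho(b,b')=1$ and $t\in Y$. Then
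\[
\frac1{|X|}\sum_{x\in X}|\sigma_x|\big(\{y:\rho(b(x),b(y))<D/4\}\big)\leq\varepsilon+\frac1D.
\]
\end{lemma}

\begin{proof}
Fix $y\in X$ and $t\in Y$, and write $\mu(b)=|\sigma_{(b,t)}|(\{y\})$ and $r(b)=\rho(b,b(y))$. Let $\varphi(r)=\min\{1,(2/3)^{r-D/4}\}$. Summing over the edges $bb'$ of $Q$, oriented so that $r(b')=r(b)+1$, we have
\[
\sum_{bb'}|\mu(b)-\mu(b')|\geq\sum_{bb'}\varphi(r(b))(\mu(b)-\mu(b'))=\sum_b\mu(b)\psi(r(b)),
\]
where $\psi(r)=(D-r)\varphi(r)-r\varphi(r-1)$. Now $\psi(r)\geq D/2$ if $r<D/4$, $\psi(r)\geq0$ if $r\leq 2D/5$, and $\psi(r)\geq-D(2/3)^{3D/20-1}$ otherwise. After summation over $y$ and $t$, the left-hand side is at most $\frac12D|X|\varepsilon$. Dividing by $\frac12D|X|$ gives the result.
\end{proof}

We use the following parameters, in which logarithms are natural:
\begin{gather*}
L=D^{21/41},\qquad \ell=L^4/D^2=D^{2/41},\qquad J=L\ell=D^{23/41},\qquad R=L^2/10,\\
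W=5\sqrt{DL}=5D^{31/41},\qquad m=\lceil 50W\rceil,\qquad K=\frac{W}{\sqrt D\log D}=\frac{5\sqrt L}{\log D},\\
\beta=20J/D,\qquad p=\lceil D\log^4D\rceil.
\end{gather*}
Links will have length $\ell$, typical points will be at distance at least $J$ from a given port, and $R$ will bound the diameter. Comparison of exponents gives
\begin{equation}\label{eq:parameters}
KJ=o(D),\qquad \beta^4D=o(1),\qquad \beta^2m=o(1),\qquad (\beta KJ)^2=o(m).
\end{equation}
The last of these relations is the one that determines the exponent $21/41$.

Let $\Sigma=\{-p^{-1/2},p^{-1/2}\}^p$, a subset of the Euclidean unit sphere of $\R^p$. We need some standard inequalities, for which see \cite{BLM}.
\begin{enumerate}[label=(C\arabic*)]
\item (Hoeffding) If $g$ is uniform on $\{-1,1\}^k$ and $t>0$, then $\PP(\da{g}{v}\geq t)\leq \exp(-t^2/(2|v|^2))$. If $\xi$ takes values in $[-2,2]$ and $\E\xi\leq0$, then $\E e^{\lambda\xi}\leq e^{2\lambda^2}$ for $\lambda\geq0$.
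\item (Chernoff) A sum of independent indicators having mean $\mu$ is at least $k$ with probability at most $(e\mu/k)^k$. It differs from $\mu$ by more than $\mu/3$ with probability at most $2e^{-\mu/C}$.
\item (Bernstein) If $a_1,\ldots,a_k$ are independent and uniform on $\Sigma$, then $\frac56k\leq|\sum_i a_i|^2\leq\frac76k$ outside an event of probability at most $2e^{-p/C}$.
\item (Talagrand) If $a$ is uniform on $\Sigma$ and $G:\R^p\to\R$ is convex and $\lambda$-Lipschitz, then $G(a)$ differs from its median by at least $t$ with probability at most $4\exp(-pt^2/(16\lambda^2))$.
\end{enumerate}
In (C3), Bernstein's inequality is applied to the squares of the $p$ coordinates of $\sum_i a_i$, which are independent and subgaussian.

\section{The proof of Theorem \ref{th:main}}\label{sec:proof}

We choose in turn the ports, a finite group and a family of vectors. A \emph{walk} in $Q$ is a sequence whose consecutive terms are equal or adjacent. We call a collection of subsets of $Q$ \emph{$h$-accessible from $b$} if a single walk of at most $h$ steps, starting at $b$, meets all of them.

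\begin{lemma}\label{lm:ports}
There are sets $P_c\subseteq Q$, $c\in\cC$, called ports, with $|\cC|\leq e^{D/2}$ and the following properties.
\begin{enumerate}[label=\textup{(P\arabic*)}]
\item Each $b\in Q$ belongs to between $\frac12D^3$ and $2D^3$ ports.
\item If $\rho(b,b')\geq D/4$, then at most $D^2$ indices $c$ satisfy both $b\in P_c$ and $\rho(b',P_c)<J$.
\item For each $b\in Q$, at most $D^{Cm}$ tuples in $\cC^{2m}$ index a collection of ports that is $2KJ$-accessible from $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g$ be uniform on $Q$ and set $\theta=\PP(\da{g}{b}\geq20J)$, which is independent of $b\in Q$. Note that $20J=\beta D$. Since $\beta^4D=o(1)$, Stirling's formula, applied to the least attainable value that is at least $\beta D$, gives $\theta\geq D^{-1}e^{-\beta^2D/2}$. Let $\cC$ have $\lfloor D^3/\theta\rfloor$ elements, so that
\begin{equation}\label{eq:C}
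|\cC|\leq D^4e^{\beta^2D/2}\leq e^{D/2}.
\end{equation}
Choose independent uniform $g_c\in Q$ and let $P_c=\{b:\da{g_c}{b}\geq20J\}$. We show that each property fails with probability $o(1)$.

For (P1) this follows from (C2) and a union bound over $b$. For (P2), the two conditions on $c$ imply $\da{g_c}{b+b'}\geq38J$. As $|b+b'|^2\leq3D$, this has probability at most $e^{-0.6\beta^2D}$ by (C1). By \eqref{eq:C} the expected number of such $c$ is at most $1$, so (C2) and a union bound over $(b,b')$ apply.

We turn to (P3). Fix $b$ and put $h=\lfloor 2KJ\rfloor$. Let $q_s$ be the probability that $s$ given ports, having distinct indices, are $h$-accessible from $b$, with $q_0=1$. We claim that
\begin{equation}\label{eq:first}
|\cC|^sq_s\leq D^{Cm},\qquad 0\leq s\leq2m.
\end{equation}
Let $s\geq1$ and denote the corresponding vectors by $g_1,\ldots,g_s$. Set
\[
Y=\max\sum_{i=1}^s\da{g_i}{b_{t_i}-b},
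\]
where the maximum is over all walks $b=b_0,\ldots,b_h$ and all times $t_1,\ldots,t_s\in\{0,\ldots,h\}$. Accessibility implies $\sum_i\da{g_i}{b}+Y\geq s\beta D$. By Markov's inequality,
\[
q_s\leq e^{-s\beta^2D}\,\E\exp\Big(\beta\sum_i\da{g_i}{b}+\beta Y\Big)\leq e^{-s\beta^2D/2}\,\E'e^{\beta Y}.
\]
Here $\E'$ refers to the probability measure having density $(\cosh\beta)^{-sD}\exp(\beta\sum_i\da{g_i}{b})$, and we used $\cosh\beta\leq e^{\beta^2/2}$.

Under this measure the signs $g_i(k)b(k)$ are independent and have positive mean. The variable $Y$ is a maximum of at most $(D+1)^{h+s}$ terms, each of which is $-2$ times a sum of at most $sh$ distinct such signs. Hence (C1), with $\lambda=s^{-1/2}$, gives $\E'e^{Y/\sqrt s}\leq(D+1)^{h+s}e^{2h}$. By \eqref{eq:parameters} we have $\beta\sqrt s\leq1$, and
\[
\beta\sqrt s\,(h+s)\leq\tfrac12(s+\beta^2h^2)+s\leq4m.
\]
Jensen's inequality therefore yields $\E'e^{\beta Y}\leq(\E'e^{Y/\sqrt s})^{\beta\sqrt s}\leq D^{Cm}$. Together with \eqref{eq:C}, this proves \eqref{eq:first}.

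Let $Z$ be the number of tuples counted in (P3). We expand $\E Z^D$ as a sum over sequences of $2mD$ indices, arranged in $D$ blocks of length $2m$. Each position either holds a new index or repeats an earlier position, so there are at most $(2mD)^{2mD}$ patterns of repetition. Suppose that the $i$th block of a pattern holds $s_i$ new indices. Then at most $\prod_i|\cC|^{s_i}$ sequences have this pattern. For each of them, all $D$ blocks are accessible with probability at most $\prod_iq_{s_i}$, because the new ports in different blocks are independent. Thus $\E Z^D\leq(D^{Cm})^D$ by \eqref{eq:first}. With the same constant, $Z>4D^{Cm}$ has probability at most $4^{-D}$, and a union bound over $b$ completes the proof.
\end{proof}

Fix such ports. Consider the free group on the generators $(c,i)$, where $c\in\cC$ and $1\leq i\leq D^3$. The generators $(c,i)$ and their inverses are the \emph{letters of $c$}, so each port has $2D^3$ letters. The ports of a word are the ports of its letters. For $b\in Q$ define two sets of reduced words:
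\begin{itemize}
\item $T_b$ consists of those having at most $D/\ell$ letters and whose ports are $D$-accessible from $b$;
\item $S_b$ consists of those having at most $2m$ letters and whose ports are $2KJ$-accessible from $b$.
\end{itemize}
The set $T_b$ is closed under taking prefixes, so it is a subtree of the Cayley tree. There are $(D+1)^D$ walks of $D$ steps from $b$, and each meets at most $2D^3(D+1)$ ports. This and (P3) give
\begin{equation}\label{eq:words}
|T_b|\leq D^{CD}\qquad\text{and}\qquad|S_b|\leq D^{Cm}.
\end{equation}

\begin{lemma}\label{lm:group}
There is a homomorphism from the free group into a group $\Gamma$, with $|\Gamma|\leq D^{CD}$, that is injective on every $T_b$.
\end{lemma}

\begin{proof}
The matrices $A=\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $B=\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$ generate a free group, so the matrices $A^kBA^{-k}$, $k\geq1$, are free generators of a subgroup of $SL_2(\Z)$. Our free group has rank at most $e^D$. Hence it embeds in $SL_2(\Z)$ in such a way that the generators and their inverses have entries of modulus at most $e^{CD}$.

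There are at most $D^{CD}$ elements $u^{-1}v$, where $u\neq v$ belong to a common $T_b$. For each of them, the matrix $u^{-1}v-I$ has a non-zero entry of modulus at most $e^{CD^2}$, and this entry has at most $CD^2$ prime divisors. Some prime $q\leq D^{CD}$ divides none of the chosen entries. Take $\Gamma=SL_2(\Z/q\Z)$.
\end{proof}

We let words act on $\Gamma$ by right multiplication. For each $\gamma\in\Gamma$ and each generator $s$, choose $a(\gamma,s)\in\Sigma$ uniformly and independently, and put $a(\gamma s,s^{-1})=-a(\gamma,s)$. Extend this to words by the rule
\[
a(\gamma,uv)=a(\gamma,u)+a(\gamma u,v).
\]
Free reduction of $u$ does not alter $a(\gamma,u)$. In what follows $|u|$ is the number of letters of $u$, and a product of words that is said to belong to a set of reduced words is understood to involve no cancellation. Set $k_0=\lceil300D/m\rceil$.

\begin{lemma}\label{lm:vectors}
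With probability $1-o(1)$, the following hold for all $b\in Q$ and $\gamma\in\Gamma$.
\begin{enumerate}[label=\textup{(V\arabic*)}]
\item If $uv\in T_b$, then $\frac56|v|\leq|a(\gamma u,v)|^2\leq\frac76|v|$.
\item Suppose that $uv_iv_i'\in T_b$, $v_iv_i'\in S_b$ and $|v_i|=|v_i'|=m$ for $1\leq i\leq k_0$, and that the $v_i$ are distinct. Then $|\sum_ia(\gamma uv_i,v_i')|^2\leq\frac76k_0m$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lm:group}, for fixed $b$ and $\gamma$, distinct edges of the tree $T_b$ carry independent vectors. The sums in (V1) and (V2) run over $|v|$ and $k_0m$ distinct edges, respectively. By \eqref{eq:words} and the bound $k_0m\leq301D$, there are at most $D^{CD}$ sums to consider. Since $D\log D=o(p)$, the result follows from (C3).
\end{proof}

We can now define our space. Let $\T$ be the image of $p^{-1/2}\Z^p$ in the flat torus $\R^p/p^{3/2}\Z^p$. The difference of two points of this torus will be represented by a vector of least Euclidean norm. Vectors of norm at most $10\sqrt D$ are much shorter than the period, so they can be manipulated as in $\R^p$. Set
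\[
X=Q\times\Gamma\times\T,\qquad\text{so that}\qquad\log|X|\leq CD\log^5D,
\]
and write $x=(b(x),\gamma(x),w(x))$. We give $X$ edges of two kinds.
\begin{itemize}
\item A \emph{cube edge}, of length $1$, joins $(b,\gamma,w)$ to $(b',\gamma,w)$ whenever $\rho(b,b')=1$.
\item A \emph{link}, of length $\ell$, goes from $(b,\gamma,w)$ to $(b,\gamma s,w+a(\gamma,s))$ whenever $s$ is a letter of $c$ and $b\in P_c$. We call it a $c$-link. Its reverse is the link that has letter $s^{-1}$ and starts at the other end.
\end{itemize}
Let $d$ be the minimum of $R$ and the path distance. Thus $X$ consists of copies of $Q$, any two of which are linked only over ports.

The \emph{word} of a path is the free reduction of the sequence of letters of its links. If a path starting at $y$ has length at most $D$, then its word $u$ belongs to $T_{b(y)}$, and the last coordinate of its endpoint is $w(y)+a(\gamma(y),u)$. We say that a path, or a word, \emph{avoids $c$} if it uses no letter of $c$.

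\begin{lemma}\label{lm:displacement}
Assume \textup{(V1)}. If a path of length $t\leq D$ joins $y$ to $y'$, then $|w(y)-w(y')|^2\leq7t/(6\ell)$. If $d(y,y')<R$, then $|w(y)-w(y')|\leq\sqrt D$.
\end{lemma}

\begin{proof}
The first statement is immediate. Since $R=D\sqrt\ell/10$, a path of length less than $R$ can be split into at most $2R/D+1\leq\frac12\sqrt\ell$ paths of length at most $D$. The second statement follows.
\end{proof}

Our next task is to attach to each link $e$ a set $A_e\subseteq X$ of points that lie on the side of its initial vertex. Given a point $z$ of the flat torus and $j\in\Z$, define
\[
V_z(y)=\frac{|w(y)-z|^2}{W},\qquad
\cost_{z,j}(\pi)=\frac{\len(\pi)}J+K\max_{y\in\pi}\big(|V_z(y)-j|-3\big)_+,
\]
where $y\in X$ and $\pi$ is a path. Thus a path is charged for its length, and for leaving a spherical shell about $z$. We write $w(\pi)$ for the last coordinate of the endpoint of $\pi$.

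Let $e$ be a $c$-link from $x$, with letter $s$. Put $a_e=a(\gamma(x),s)$ and $z_e=w(x)+\frac12a_e$. The reverse link $\bar e$ satisfies $a_{\bar e}=-a_e$ and $z_{\bar e}=z_e$. Define
\[
U_{e,j}(y)=\sup_\pi\Big(\min\{K,\da{a_e}{w(\pi)-z_e}\}-\cost_{z_e,j}(\pi)\Big),
\]
the supremum being over all paths that start at $y$ and avoid $c$. Finally, let $A_e$ be the set of $y\in X$ such that $|w(y)-z_e|\leq2\sqrt D$ and
\begin{equation}\label{eq:Ae}
U_{e,j}(y)-U_{\bar e,j}(y)\leq-\tfrac12\qquad\text{for every $j\in\Z$ satisfying }|V_{z_e}(y)-j|\leq2.
\end{equation}

\begin{lemma}\label{lm:separation}
Assume \textup{(V1)} and let $e$ be a $c$-link. Every path from $A_e$ to $A_{\bar e}$ that avoids $c$ has length at least $J/2$.
\end{lemma}

\begin{proof}
Suppose that such a path $\pi_0$, of length less than $J/2$, joins $y\in A_e$ to $y'\in A_{\bar e}$. By Lemma \ref{lm:displacement}, $w$ stays within $\sqrt L$ of $w(y)$ along $\pi_0$. Hence $V_{z_e}$ stays within $(4\sqrt{DL}+L)/W\leq1$ of $V_{z_e}(y)$.

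Choose $j$ with $|V_{z_e}(y)-j|\leq1$. Then $|V_{z_e}-j|\leq2$ along $\pi_0$, so placing $\pi_0$ or its reverse in front of another path increases the cost by at most $\len(\pi_0)/J<\frac12$. Therefore each of $U_{e,j}$ and $U_{\bar e,j}$ changes by less than $\frac12$ between $y$ and $y'$. However, by \eqref{eq:Ae}, their difference is at most $-\frac12$ at $y$ and at least $\frac12$ at $y'$. This is a contradiction.
\end{proof}

The last lemma shows that these sets are large. It is important that it holds for every $y$, because we have no control over where the measures $\sigma_x$ put their mass.

\begin{lemma}\label{lm:walls}
The vectors $a(\gamma,s)$ can be chosen so that \textup{(V1)} holds, together with the following property. Whenever $x,y\in X$, $b(x)\in P_c$ and $|w(y)-w(x)|\leq\sqrt D+1$, we have $y\in A_e$ for all but at most $2D^2$ of the $2D^3$ $c$-links $e$ starting at $x$.
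\end{lemma}

\begin{proof}
Fix $x,y$ and $c$ as in the statement, and write $z=w(x)$, $b=b(y)$ and $\gamma=\gamma(y)$. Condition on all the vectors belonging to letters of ports other than $c$, and assume that (V1) and (V2) hold for all words that avoid $c$. The paths that avoid $c$ are now determined. The vectors $a_e$ of the $c$-links starting at $x$ are still uniform, and they are independent because their letters belong to $T_{b(x)}$. Whether $y\in A_e$ depends only on $a_e$. We shall prove that
\begin{equation}\label{eq:goal}
\PP(y\notin A_e)\leq D^{-2}.
\end{equation}
Granting this, (C2) shows that more than $2D^2$ links fail with conditional probability at most $(e/D)^{2D^2}$. There are at most $\exp(CD\log^5D)$ triples $(x,y,c)$, so a union bound and Lemma \ref{lm:vectors} then complete the proof.

Write $a=a_e$. Certainly $|w(y)-z_e|\leq2\sqrt D$. Every vertex $y'$ of a path that starts at $y$, avoids $c$ and has length at most $2KJ$ satisfies $|w(y')-z|\leq2\sqrt D$, by (V1) and \eqref{eq:parameters}. For such vertices,
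\begin{equation}\label{eq:centres}
|V_{z_e}(y')-V_z(y')|\leq\frac{3\sqrt D}W=\frac3{K\log D}.
\end{equation}
Thus it is enough to verify the inequality in \eqref{eq:Ae} for the integers $j$ with $|V_z(y)-j|\leq\frac52$. There are at most six of these, and they do not depend on $a$. Fix one.

Let $\Pi$ be the set of paths that start at $y$, avoid $c$, have length at most $2KJ$, and satisfy $|V_z-j|\leq6$ at every vertex. Let $\cU\subseteq T_b$ be the set of their words. Both sets are independent of $a$. Each prefix of the word of a path is the word of an initial segment of that path, so $\cU$ is closed under taking prefixes. Every subword of an element of $\cU$ having at most $2m$ letters belongs to $S_b$. For $u\in\cU$, put
\[
r(u)=w(y)-z+a(\gamma,u).
\]
Then $|r(u)|\leq2\sqrt D$, and any two of the numbers $|r(u)|^2$ differ by at most $12W\leq m/4$.

We first show that $\cU$ has few long branches. Call $u\in\cU$ a \emph{stem} if it is empty, or if $|u|$ is a multiple of $m$ and $u$ has an extension in $\cU$ by $m$ further letters. Let $uvv'\in\cU$, where $|v|=|v'|=m$. By (V1),
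\begin{align*}
\frac m4\geq|r(uvv')|^2-|r(uv)|^2
&=2\da{r(u)}{a(\gamma uv,v')}+|a(\gamma u,vv')|^2-|a(\gamma u,v)|^2\\
&\geq2\da{r(u)}{a(\gamma uv,v')}+\frac m2.
\end{align*}
Hence $\da{r(u)}{a(\gamma uv,v')}\leq-m/8$. If, for a fixed $u$, this happened for $k_0$ distinct words $v$, then summing and applying (V2) would give
\[
\frac{k_0m}8\leq2\sqrt D\,\sqrt{\tfrac76k_0m}.
\]
This is impossible, since $k_0m\geq300D$. So each stem has fewer than $k_0\leq D$ extensions by $m$ letters that are again stems. Words in $\cU$ have at most $2KL$ letters, and $K=o(m)$. Therefore there are at most $D^L$ stems altogether.

Every element of $\cU$ has the form $uv$, where $u$ is a stem and $v\in S_b$. By \eqref{eq:words} there are at most $D^{Cm}$ such pairs. We have $r(uv)=r(u)+a(\gamma u,v)$, where $|r(u)|^2\leq4D$ and $|a(\gamma u,v)|^2\leq\frac73m$. By (C1), the probability that one of these vectors has inner product with $a$ of modulus at least $K/3$ is at most
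\[
2D^L\exp\Big(-\frac{pK^2}{72D}\Big)+2D^{Cm}\exp\Big(-\frac{pK^2}{42m}\Big).
\]
This is at most $D^{-3}$, because $pK^2\geq W^2\log^2D=25DL\log^2D$ and $m\leq51W$. Outside this event,
\begin{equation}\label{eq:progress}
|\da{a}{w(\pi)-z}|\leq K-1\qquad\text{for all }\pi\in\Pi.
\end{equation}

Next, define
\[
G(\xi)=\max_{\pi\in\Pi}\big(\da{\xi}{w(\pi)-z}-\cost_{z,j}(\pi)\big),\qquad\xi\in\R^p.
\]
This function is convex and $2\sqrt D$-Lipschitz, and its definition does not involve $a$. The variables $G(a)$ and $G(-a)$ may be large, but they have the same median. By (C4) and the choice of $p$, outside an event of probability at most $D^{-3}$ we have
\begin{equation}\label{eq:odd}
|G(a)-G(-a)|\leq\tfrac14.
\end{equation}

Assume \eqref{eq:progress} and \eqref{eq:odd}, and consider the suprema defining $U_{e,j}(y)$ and $U_{\bar e,j}(y)$. The trivial path has zero cost and contributes more than $-K$ to each. A path outside $\Pi$ has $\cost_{z_e,j}$ greater than $2K$, either because of its length or by \eqref{eq:centres}, so it contributes less than $-K$. Hence both suprema may be restricted to $\Pi$.

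On $\Pi$, the truncation at $K$ has no effect, by \eqref{eq:progress} and the identity
\[
\da{a}{w(\pi)-z_e}=\da{a}{w(\pi)-z}-\tfrac12.
\]
Moreover, $\cost_{z_e,j}$ and $\cost_{z,j}$ differ there by at most $3/\log D$, by \eqref{eq:centres}. Consequently,
\[
U_{e,j}(y)-U_{\bar e,j}(y)\leq\big(G(a)-\tfrac12\big)-\big(G(-a)+\tfrac12\big)+\frac6{\log D}\leq-\frac12.
\]
Summing the exceptional probabilities over $j$ gives $\PP(y\notin A_e)\leq12D^{-3}$, which proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Fix vectors as in Lemma \ref{lm:walls}, and apply Lemma \ref{lm:reduction} to $(X,d)$ and $L$. Suppose, for a contradiction, that $\Lambda=\aext(|X|)\leq L/20$.

For $x\in X$, let $B_x=\{y:d(x,y)<R\}$ and $\chi_x=1-d(x,\cdot)/R$. Then $0\leq\chi_x\leq1$, and $\chi_x$ vanishes outside $B_x$. By \eqref{eq:lip},
\[
\sigma_x(\chi_x)\geq1-\frac{\Lambda L}{2R}=1-\frac{5\Lambda}L.
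\]

Let $e$ be a $c$-link from $x$ to $x'$, and set $A_e'=\{y\in A_e:\rho(b(y),P_c)\geq J\}$. A path of length less than $J/2$ that starts in $A_e'$ cannot reach the port $P_c$, so it avoids $c$. By Lemma \ref{lm:separation} and the fact that $R\geq J$, we have $d(A_e',A_{\bar e})\geq J/2$. Define
\[
f_e=\chi_x\cdot\big(1-2d(\cdot,A_e')/J\big)_+,
\]
with $f_e=0$ if $A_e'$ is empty. Then $0\leq f_e\leq\chi_x$ and $\Lip(f_e)\leq3/J$. Also, $f_e=\chi_x$ on $A_e'$ and $f_e=0$ on $A_{\bar e}$. We use $f_e$ to compare the measures at the two ends of the link. On the one hand, \eqref{eq:lip} gives
\[
\sigma_x(f_e)-\sigma_{x'}(f_e)\leq\frac{3\Lambda\ell}J=\frac{3\Lambda}L.
\]
On the other hand,
\[
\sigma_x(f_e)\geq\sigma_x(\chi_x)-|\sigma_x|(B_x\setminus A_e')\qquad\text{and}\qquad\sigma_{x'}(f_e)\leq|\sigma_{x'}|(B_x\setminus A_{\bar e}).
\]
Together these yield
\begin{equation}\label{eq:key}
1\leq\frac{8\Lambda}L+|\sigma_x|(B_x\setminus A_e')+|\sigma_{x'}|(B_x\setminus A_{\bar e}).
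\end{equation}

Now choose $x\in X$ uniformly, then $c$ uniformly subject to $b(x)\in P_c$, and then a $c$-link $e$ from $x$ uniformly. Since $b(x')=b(x)$, the reverse link $\bar e$ has the same distribution as $e$. By Lemma \ref{lm:displacement}, every $y\in B_x$ satisfies $|w(y)-w(x)|\leq\sqrt D$ and $|w(y)-w(x')|\leq\sqrt D+1$. Applying Lemma \ref{lm:walls} at $x'$, together with \eqref{eq:tv}, we obtain
\[
\E\,|\sigma_{x'}|(B_x\setminus A_{\bar e})\leq\frac{1+\Lambda}D.
\]

Next, fix $x$ and $y\in B_x$ such that $\rho(b(x),b(y))\geq D/4$. The probability that $y\notin A_e'$ is at most $3/D$, by (P1), (P2) and Lemma \ref{lm:walls}. The remaining points $y$ are covered by Lemma \ref{lm:spread}, which applies with $\varepsilon=2\Lambda/L$ by \eqref{eq:tv}. Hence
\[
\E\,|\sigma_x|(B_x\setminus A_e')\leq\frac{3(1+\Lambda)}D+\frac{2\Lambda}L+\frac1D.
\]
Taking expectations in \eqref{eq:key}, we arrive at
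\[
1\leq\frac{10\Lambda}L+\frac{5(1+\Lambda)}D\leq\frac12+o(1),
\]
which is false for large $D$. Therefore $\aext(|X|)>\frac1{20}D^{21/41}$.

Finally, recall that $\log|X|\leq CD\log^5D$. Given a large $n$, we can choose $D\geq\log n/(C(\log\log n)^5)$ in such a way that $|X|\leq n$. As $\aext$ is non-decreasing and $5\cdot\frac{21}{41}<3$, the theorem follows.
\end{proof}

We have no reason to believe that the exponent $21/41$ is optimal, and the following question remains.

\begin{problem}
Is $\aext(n)\leq C(\log n)^{\alpha}$ for some $\alpha<1$?
\end{problem}

Our argument gives no useful bound on the dimension of a normed space containing $X$. For subsets of a $k$-dimensional normed space, an extension constant of order $k$ is always attainable \cite{JLS}, while the Kadec--Snobar theorem gives $\sqrt k$ for linear operators defined on subspaces. This suggests the following analogue of Theorem \ref{th:main}.

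\begin{problem}
Are there $\varepsilon>0$ and normed spaces of arbitrarily large dimension $k$, in which extending Banach space-valued Lipschitz maps from some subset to the whole space can cost a factor of $k^{1/2+\varepsilon}$?
\end{problem}

\end{document}
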